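# Optimal rates in the almost splitting theorem and in the stability of the Talenti comparison for RCD(K,N) spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a harmonic function on a ball of an $\mathrm{RCD}(-\delta,N)$ space, $N>4$, such that $|\nabla u|^2$ is $\delta$-close to $1$ in $L^1$. We prove that a smaller ball splits off a line with measured Gromov–Hausdorff error $C(N)\delta^{1/(N-1)}$, and that this exponent is optimal. No non-collapsing assumption is made. As an application, an $\mathrm{RCD}(N-1,N)$ space, $N>3$, with deficit $\delta$ in the Lichnerowicz, Lévy–Gromov, Talenti or St. Venant inequality lies within $C\delta^{1/N}$ of a spherical suspension. This exponent is optimal too. The results appear to be new also for Riemannian manifolds.

## 1. Introduction

Sharp inequalities under a lower Ricci bound usually force a product or warped product structure in the case of equality. Since the work of Cheeger and Colding [CC96], one also expects near equality to force closeness to such a structure in the measured Gromov–Hausdorff (mGH) sense. The basic instance is their almost splitting theorem, whose $\mathrm{RCD}$ version follows from Gigli's splitting theorem [Gi13].

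Another instance is the starting point of this paper. Mondino and Vedovato [MV20] extended Talenti's comparison [Ta76] to $\mathrm{RCD}(N-1,N)$ spaces $\mathsf X$: if $u$ solves $-\Delta u=f$ in $\Omega\subset\mathsf X$ with zero boundary values, then its symmetrization $u^\star$ lies below the solution $w$ of the symmetrized problem. They also showed that $\mathsf X$ is close to a spherical suspension when $w-u^\star$ is small, provided $\Omega$ is a ball and $f$ is controlled in $W^{1,2}$. Their proof is by compactness and gives no rate.

Quantitative results in this area mostly concern something other than the full geometry of the space. They control the diameter [BBG85], the isoperimetric set [CMM19], the eigenfunction [CMS23], or the distribution of an almost extremal function [FV26]. For Talenti's inequality in $\mathbb R^n$, see [ALM26]. For the space itself, effective bounds can be extracted from the Cheeger–Colding method (see for instance [Au05, Xu19]), with a loss at each step. To our knowledge the optimal exponent was not known, either for almost splitting or for closeness to a suspension.

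The main result (Theorem 3.8) gives it. If $N>4$ and $u$ is harmonic on a ball of an $\mathrm{RCD}(-\delta,N)$ space, with $\int\big||\nabla u|^2-1\big|\le\delta$, then on a smaller ball there is a projection $\mathrm{pr}$ onto $\{u=0\}$ such that
$$
\Big|\,\mathsf d(x,y)-\sqrt{|u(x)-u(y)|^2+\mathsf d(\mathrm{pr}\,x,\mathrm{pr}\,y)^2}\,\Big|\le C(N)\,\delta^{\frac1{N-1}}\qquad\text{for all }x,y .
$$
The measure splits with the same error. For an $\mathrm{RCD}(N-1,N)$ space with $N>3$ we deduce:

- its mGH distance from a spherical suspension is at most $C(\lambda_1-N)^{1/N}$ (Theorem 4.1), which quantifies the almost rigidity in Obata's theorem [Cr82, CC96, Ke15b];
- the same bound holds in terms of the Lévy–Gromov, Talenti and St. Venant deficits, for every open set $\Omega$ and every datum $f\in L^2$ (Theorem 5.2);
- none of these exponents can be improved (Proposition 5.3).

There are two limitations. First, as in [CC96], the cross-section is a compact metric measure space on which we assert no curvature bound. Second, in the remaining low dimensions the proofs give every exponent below $1/3$, and we do not claim that this is optimal.

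The proof has three ingredients.

The first is the gradient flow of $u$. We control it outside a small set by a maximal function of the Hessian, following [CDL08, KW11, CN12, BS20, BDS22]. Our estimate is a variant of the one in [BS20], with the heat kernel in place of the Green function.

The second is that the resulting error is spread along flow lines, which gains one dimension.

The third converts integral estimates into estimates for all pairs of points. In place of the segment inequality, we smooth along a single geodesic by the heat flow, at a scale that grows away from the endpoints. By the Bakry–Ledoux inequality [BL06, EKS15], varying the scale costs only a second order term.

The Appendix states the results for smooth manifolds.

## 2. Preliminaries

The constants $C,c>0$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $N$ unless stated otherwise. We write $(f)_B$ for the mean of $f$ on $B$. All measures have full support.

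### 2.1. Analysis on RCD spaces

Let $(\mathsf Z,\mathsf d,\mathfrak m)$ be an $\mathrm{RCD}(-\delta,N)$ space with $0\le\delta\le1$. The Bishop–Gromov and Poincaré inequalities hold [St06, Ra12]. Hence the maximal function theorem and the De Giorgi–Moser estimates are available [BB11]. There are cut-off functions between concentric balls with bounded gradient and Laplacian [MN19]. Harmonic functions are locally Lipschitz [Ji14], and they satisfy, in the sense of measures [Gi18],
$$\tfrac12\Delta|\nabla u|^2\ge|\mathrm{Hess}\,u|^2-\delta|\nabla u|^2. \tag{2.1}$$

Let $P_t$ be the heat flow and $p_t$ its kernel. For bounded $t$ one has [JLZ16, St95]
$$
p_t(x,y)\ge\frac{c\,e^{-\mathsf d(x,y)^2/3t}}{\mathfrak m(B_{\sqrt t}(x))},\qquad
\big(p_t+\sqrt t\,|\nabla p_t|+t|\Delta p_t|\big)(x,y)\le\frac{C\,e^{-\mathsf d(x,y)^2/5t}}{\mathfrak m(B_{\sqrt t}(x))}. \tag{2.2}
$$

Let $f$ be Lipschitz with bounded support. The Bakry–Ledoux inequality [EKS15] gives
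$$|\nabla P_tf|^2+\tfrac{2t}N(\Delta P_tf)^2\le e^{2\delta t}P_t|\nabla f|^2 .$$
Put $f_\rho=P_{\rho^2}f$. The functions $\Delta P_tf$ and $P_t|\nabla f|^2$ are continuous. Hence, along every Lipschitz curve $(\gamma(s),\rho(s))$ in $\mathsf Z\times(0,1]$,
$$
\Big|\frac{d}{ds}f_{\rho}(\gamma)\Big|\le e^{\delta}\big(P_{\rho^2}|\nabla f|^2\big)^{1/2}(\gamma)\,\sqrt{|\dot\gamma|^2+2N\dot\rho^2}\quad\text{for a.e. }s. \tag{2.3}
$$

**Lemma 2.1.** *If $f$ is Lipschitz and $S$ is a bounded Borel set, then*
$$\lim_{\tau\to0}\frac1{2\tau}\iint_{S\times S}p_\tau(x,y)\,(f(x)-f(y))^2\,d\mathfrak m\,d\mathfrak m=\int_S|\nabla f|^2\,d\mathfrak m .$$

*Proof.* We may assume that $f$ has bounded support. The integral in $y$ over all of $\mathsf Z$ equals
$$2\int_0^\tau P_s|\nabla P_{\tau-s}f|^2ds+(P_\tau f-f)^2 .$$
Divided by $2\tau$, this tends to $|\nabla f|^2$ in $L^1$. By (2.2), the set $S\times S^c$ contributes at most $C\iint_{S\times S^c}p_{C\tau}$, which tends to $0$. ∎

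### 2.2. Gradient flows

Let $\bar u$ be Lipschitz, with bounded support and bounded Laplacian. Then $\mathrm{Hess}\,\bar u\in L^2$, and $\nabla\bar u$ has a unique regular Lagrangian flow $\phi_t$, $t\in\mathbb R$. We use the following properties [AT14, BS20].

- One has $\phi_{t+s}=\phi_t\circ\phi_s$ a.e., and trajectories have speed $|\nabla\bar u|$.
- The density of $(\phi_t)_\sharp\mathfrak m$ is $\exp(-\int_0^t\Delta\bar u\circ\phi_{-s}\,ds)$.
- For Lipschitz $F$, one has $\frac d{dt}F\circ\phi_t=(\nabla\bar u\cdot\nabla F)\circ\phi_t$, both along a.e. trajectory and in $L^1_{\rm loc}$. The analogous formula holds for Lipschitz functions of two variables along a.e. pair of trajectories.

Uniqueness is local: if two such fields agree on an open set, then a.e. their trajectories agree while they remain in it. To see this, concatenate the two flows and apply the uniqueness theorem.

### 2.3. Spherical suspensions

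Let $\mathfrak m_N=h_N\,dt$ be the probability measure on $[0,\pi]$ with $h_N$ proportional to $\sin^{N-1}$. Let $(\mathsf Y,\mathsf d,\mathfrak m_{\mathsf Y})$ be a compact metric space of diameter at most $\pi$, with a probability measure that need not have full support. Its *spherical suspension* $\Sigma$ is $[0,\pi]\times\mathsf Y$ with each end collapsed to a point. It carries the measure $\mathfrak m_N\otimes\mathfrak m_{\mathsf Y}$ and the distance [BH99, I.5]
$$\cos\mathsf d_\Sigma=\cos\theta\cos\theta'+\sin\theta\sin\theta'\cos\mathsf d(y,y').$$
It has diameter $\pi$, and its metric cone is $C(\Sigma)=\mathbb R\times C(\mathsf Y)$.

For compact metric probability spaces, $\mathsf d_{\rm mGH}$ denotes the infimum, over isometric embeddings in a common space, of the sum of the Hausdorff distance and the Wasserstein distance $W_1$. We set
$$\mathrm D(\mathsf X)=\inf_\Sigma\mathsf d_{\rm mGH}(\mathsf X,\Sigma).$$

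### 2.4. Isoperimetry and the Talenti comparison

Put $V(t)=\mathfrak m_N([0,t])$ and $\mathcal I=h_N\circ V^{-1}$. Both $\mathcal I$ and $\mathcal I^{N/(N-1)}$ are concave. Let $\mathsf X$ be an $\mathrm{RCD}(N-1,N)$ space with $\mathfrak m(\mathsf X)=1$. The Lévy–Gromov inequality reads $\mathrm{Per}(E)\ge\mathcal I(\mathfrak m(E))$.

We also need the localization behind it [CM17, CM18]. Let $\mathfrak m(E)=v\in(0,1)$. Let $\varphi$ be a $1$-Lipschitz Kantorovich potential for the transport between the positive and negative parts of $v-\mathbf 1_E$. Then $\mathfrak m=\int\mathfrak m_q\,dq$, where each $\mathfrak m_q$ is a $\mathrm{CD}(N-1,N)$ probability density on a segment, and $\mathfrak m_q(E)=v$. The optimal transport takes place along these segments. With $t$ denoting arclength, one has
$$
\mathrm{Per}(E)\ge\int\mathrm{Per}_q(E)\,dq,\qquad \int(v-\mathbf 1_E)\varphi\,d\mathfrak m\ge\int\Big|\int(v-\mathbf 1_E)\,t\,d\mathfrak m_q\Big|\,dq. \tag{2.4}
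$$

Finally, let $\Omega$ be open with $\mathfrak m(\Omega)=v\in(0,1)$, and let $f\in L^2(\Omega)$. Let $u\in W^{1,2}_0(\Omega)$ solve $-\mathcal Lu=f$, where $\mathcal L$ is $\alpha$-uniformly elliptic in the sense of [MV20]; an example is $\mathcal L=\Delta$ with $\alpha=1$. Write $\sharp$ for the decreasing rearrangement of the absolute value, and put $u^\star=u^\sharp\circ V$. The comparison theorem of [MV20, Section 3] states that
$$
u^\sharp(s)\le w^\sharp(s):=\frac1\alpha\int_s^v\frac1{\mathcal I(\xi)^2}\int_0^\xi f^\sharp\,dt\,d\xi . \tag{2.5}
$$
Here $w=w^\sharp\circ V$ is the solution of the symmetrized problem. The proof of (2.5) uses $\mathcal I$ only as a lower bound for the perimeters of the sets $\{|u|>t\}$.

## 3. A sharp almost splitting theorem for RCD(K,N) spaces

**Assumption 3.1.** Let $N>4$ and $0<\delta\le1$. The space $(\mathsf Z,\mathsf d,\mathfrak m)$ is $\mathrm{RCD}(-\delta,N)$. We fix $o\in\mathsf Z$, write $B_R=B_R(o)$, and normalize $\mathfrak m(B_1)=1$. The function $u$ is harmonic in $B_{100}$, with $u(o)=0$ and
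$$\int_{B_{100}}\big||\nabla u|^2-1\big|\,d\mathfrak m\le\delta .$$

In the lemmas below $\delta$ is small in terms of $N$, since otherwise the theorem is trivial. By Bishop–Gromov, $\mathfrak m(B_\rho(z))\ge c\rho^N$ for $z\in B_{100}$ and $\rho\le1$. We fix a cut-off $\chi$ equal to $1$ on $B_{40}$ and supported in $B_{50}$.

**Lemma 3.2.** *After dividing $u$ by a constant $1+O(\delta)$, the function $e=1-|\nabla u|^2$ is non-negative on $B_{80}$, and*
$$\int_{B_{40}}|\mathrm{Hess}\,u|^2\le C\delta,\qquad (e)_{B_\rho(z)}\le C\delta\rho^{2-N}\quad(z\in B_{38},\ \rho\le1).$$

*Proof.* By (2.1) and the local maximum principle, $|\nabla u|\le C$ on $B_{90}$. The same principle, applied to $|\nabla u|^2-1$, then gives $|\nabla u|^2\le1+C\delta$ on $B_{80}$. We normalize $u$ accordingly.

The measure $\nu=2\delta\mathfrak m-\Delta e$ dominates $2|\mathrm{Hess}\,u|^2\mathfrak m$. Moreover $\int\chi\,d\nu=\int(2\delta\chi-e\Delta\chi)\le C\delta$. This gives the Hessian bound.

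Write $p_s=p_s(z,\cdot)$. Since $\chi$ is constant on $B_2(z)$,
$$-\frac d{ds}\int\chi e\,p_s\le\int\chi p_s\,d\nu+\int e\,(2\nabla\chi\cdot\nabla p_s+p_s\Delta\chi)\le C\delta s^{-N/2}.$$
Integrate from $\rho^2$ to $1$ and use the lower bound in (2.2). ∎

Let $\phi_t$ be the flow of $\nabla\bar u$, where $\bar u=\chi u$, and put $T=21$. For $|t|\le T$, trajectories starting in $B_{16}$ have speed at most $1$ and stay in $B_{37}$, where the flow preserves $\mathfrak m$. The function $u$ is $1$-Lipschitz on $B_{40}$. Having defined $\bar u$, we modify $u$ outside $B_{40}$ so that it is $1$-Lipschitz on $\mathsf Z$ with bounded support. Set
$$M(x)=\sup_{\rho\le1}\,(|\mathrm{Hess}\,u|)_{B_\rho(x)},\qquad A=M+e .$$
Then $\int_{B_{38}}A^2\le C\delta$.

An *arc of duration $\ell$* is a curve $\alpha_\sigma=\phi_{s+\sigma}x$, $0\le\sigma\le\ell$, with $x\in B_{16}$ and $[s,s+\ell]\subset[-T,T]$.

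**Lemma 3.3.** *After discarding a null set of starting points, any two arcs $\alpha,\alpha'$ of the same duration $\ell$ satisfy, for $\tau\le1$,*
$$
|p_\tau(\alpha_\ell,\alpha'_\ell)-p_\tau(\alpha_0,\alpha'_0)|\le C\int_0^\ell\big(M(\alpha_\sigma)+M(\alpha'_\sigma)+\sqrt\tau\big)\,p_{C\tau}(\alpha_\sigma,\alpha'_\sigma)\,d\sigma . \tag{3.1}
$$
*Moreover, there is $\varepsilon=\varepsilon(N)\in(0,1)$ such that, if $\int M(\alpha_\sigma)d\sigma\le\varepsilon$ and $\int M(\alpha'_\sigma)d\sigma\le\varepsilon$, then*
$$
\mathfrak m(B_\rho(\alpha_\ell))\asymp\mathfrak m(B_\rho(\alpha_0))\ \ (\rho\le1),\qquad \mathsf d(\alpha_\ell,\alpha'_\ell)\asymp\mathsf d(\alpha_0,\alpha'_0). \tag{3.2}
$$

*Proof.* **Step 1: the commutator.** Put $\mathbf b=\nabla\bar u$ and $\mathcal C(x,y)=\mathbf b\cdot\nabla_xp_\tau+\mathbf b\cdot\nabla_yp_\tau$. We compute as in [AT14]. Take Lipschitz functions $f,k$ supported in $B_{38}$, and put
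$$f^s=P_sf,\qquad k^s=P_{\tau-s}k,\qquad J(s)=\int f^s\,\mathbf b\cdot\nabla k^s .$$
Since $\Delta\bar u=0$ on $B_{40}$, we have $\iint\mathcal C(x,y)f(x)k(y)=J(0)-J(\tau)$. Integration by parts gives
$$J'(s)=\int-2\,\mathrm{Hess}\,\bar u(\nabla f^s,\nabla k^s)+\Delta\bar u\,(\nabla f^s\cdot\nabla k^s+f^s\Delta k^s).$$

Let $\Theta=|\mathrm{Hess}\,\bar u|+|\Delta\bar u|$, so that $\|\Theta\|_{L^1}\le C$. The support of $\Delta\bar u$ is at distance at least $2$ from $B_{38}$, so the Gaussian factor absorbs the extra singularity of $\Delta k^s$. Hence (2.2) yields, for a.e. $x,y\in B_{38}$,
$$|\mathcal C(x,y)|\le C\int_0^\tau\frac{ds}{\sqrt{s(\tau-s)}}\int\Theta(z)\,p_{Cs}(x,z)\,p_{C(\tau-s)}(y,z)\,d\mathfrak m(z).$$

Suppose $s\le\tau/2$. Use half of the Gaussian factor of the first kernel to replace $z$ by $x$ in the second. The product of the kernels is then at most $C'p_{C's}(x,z)\,p_{C'\tau}(x,y)$. A dyadic decomposition gives $P_{C's}\Theta(x)\le C(M(x)+\sqrt\tau)$, where the last term accounts for $\mathsf d(x,z)\ge1/2$. The range $s\ge\tau/2$ is symmetric. Thus
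$$|\mathcal C(x,y)|\le C\big(M(x)+M(y)+\sqrt\tau\big)\,p_{C\tau}(x,y).$$

Integrating along the flow proves (3.1) for a.e. pair of starting points. This holds first for rational values of the time parameters, and then for all values by continuity.

By Lusin's theorem, almost all of $B_{16}$ is covered by compact sets $K_j=\operatorname{spt}(\mathfrak m|_{K_j})$ on which the map
$$x\mapsto(\phi_\cdot x,\ M(\phi_\cdot x))\in C([-T,T];\mathsf Z)\times L^1(-T,T)$$
is continuous. Then (3.1) extends to every pair of starting points in $\bigcup_j K_j$, including equal ones.

**Step 2: proof of (3.2).** Take $\alpha'=\alpha$ and use $p_{C\tau}(x,x)\le p_\tau(x,x)$. If $\int M(\alpha_\sigma)d\sigma\le1$, Gronwall's lemma gives $p_\tau(\alpha_\sigma,\alpha_\sigma)\asymp p_\tau(\alpha_0,\alpha_0)$ for all $\sigma$. By (2.2), this is the volume comparison.

Next let $\mathsf d(\alpha_0,\alpha_0')\le\sqrt\tau\le\varepsilon$. By (3.1) and the volume comparison,
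$$p_\tau(\alpha_\ell,\alpha_\ell')\ge\frac{c-C\varepsilon}{\mathfrak m(B_{\sqrt\tau}(\alpha_0))}.$$
For small $\varepsilon$, the upper bound in (2.2) then forces $\mathsf d(\alpha_\ell,\alpha'_\ell)\le C\sqrt\tau$. So $\mathsf d(\alpha_\ell,\alpha'_\ell)\le C\mathsf d(\alpha_0,\alpha'_0)$ when $\mathsf d(\alpha_0,\alpha'_0)\le\varepsilon$. For larger distances this is trivial. Exchanging the two ends gives the reverse bound. ∎

For $x\in B_{16}$ define
$$g(x)=\min\Big\{\varepsilon,\int_{-T}^TA(\phi_tx)\,dt\Big\},\qquad G=\{x\in B_{16}:g(x)<\varepsilon\},\qquad W=g+e .$$
The discarded null set is excluded from $G$, and we put $W=1$ outside $B_{16}$. Thus $W\ge\varepsilon$ a.e. outside $G$. Let $I(x)\subset[-T,T]$ be the largest symmetric interval on which the integral of $A(\phi_tx)$ is at most $\varepsilon$. Then $g(x)=\int_{I(x)}A(\phi_tx)\,dt$.

The next lemma is where one dimension is gained.

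**Lemma 3.4.** *Let $B=B_\rho(z)\subset B_{16}$ with $\rho\le1$. Let $S\subset B_{37}$ be a Borel set that contains $\phi_tx$ for a.e. $x\in B$ and all $t\in I(x)$. Then*
$$(W^2)_B\le C\rho^{1-N}\int_SA^2\,d\mathfrak m+C\delta\rho^{2-N}.$$

*Proof.* By Cauchy–Schwarz and the invariance of $\mathfrak m$,
$$\int_B|\nabla u|^2g^2\le C\int_SA^2(y)\int_{-T}^T(\mathbf 1_B|\nabla u|^2)(\phi_{-t}y)\,dt\,d\mathfrak m(y).$$
Along the trajectories involved, $u$ is monotone with derivative $|\nabla u|^2$. So the inner integral is at most the oscillation of $u$ on $B$, which is at most $2\rho$. To conclude, use $W^2\le2|\nabla u|^2g^2+Ce$, Lemma 3.2, and $\mathfrak m(B)\ge c\rho^N$. ∎

Taking $S=B_{37}$ we obtain
$$\mathfrak m(B\setminus G)\le C\delta\rho^{1-N}\,\mathfrak m(B). \tag{3.3}$$
We now fix the basic scale
$$r=K\delta^{1/(N-1)},$$
where $K=K(N)\geq1$ is so large that $G$ fills at least half of $B_r(z)$ for every $z\in B_{15}$. For $x\in G$ and $|t|\le4$ put $\Pi_tx=\phi_{t-u(x)}x$.

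**Lemma 3.5.** *Let $x,x'\in G\cap B_{15}$, $|s|,|s'|\le T$ and $|t|\le4$. Then*
$$u(\phi_sx)=u(x)+s+O(r),\qquad \mathsf d(\Pi_tx,\Pi_tx')\le C\big(\mathsf d(\phi_sx,\phi_{s'}x')+r\big).$$

*Proof.* By (3.2) and Lemma 3.2, for each $|\sigma|\le T$,
$$\int_{G\cap B_r(x)}e\circ\phi_\sigma\le\int_{B_{Cr}(\phi_\sigma x)}e\le C\delta r^{2-N}\mathfrak m(B_r(x))\le Cr\,\mathfrak m(B_r(x)).$$
So some $y\in G\cap B_r(x)$ has $\int_{-T}^Te(\phi_\sigma y)\,d\sigma\le Cr$. This gives the first claim for $y$, and (3.2) transfers it to $x$.

For the second claim, put $\rho=\mathsf d(\phi_sx,\phi_{s'}x')+r$, which we may assume to be small. Let $\sigma=t-u(x)-s$. The first claim gives $s'+\sigma=t-u(x')+O(\rho)$, which lies in $[-T,T]$. Flow both $\phi_sx$ and $\phi_{s'}x'$ for time $\sigma$, and apply (3.2). ∎

We next transport Lipschitz functions along the flow, keeping the sharp constant in the gradient bound.

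**Lemma 3.6.** *Let $F$ be the distance function from a point of $B_7$. There is a function $\hat F$ on $\mathsf Z\times[-3,3]$ with the following properties. It is $C$-Lipschitz, has bounded support, and is smooth in $t$ with $|\partial_t\hat F|\le1$. For $x\in G$ one has $\hat F(x,t)=F(\Pi_tx)+O(r)$. For each $t$, a.e. on $\mathsf Z$,*
$$|\nabla\hat F|\le\sqrt{1-(\partial_t\hat F)^2}+CW,\qquad|\nabla u\cdot\nabla\hat F|\le CW. \tag{3.4}$$

*Proof.* **Step 1: fixed time.** Fix $|s|\le T$. By (3.2), $\phi_s$ is bi-Lipschitz on $G$. For Lipschitz $f$, let $\tilde f$ be a Lipschitz extension of $f\circ\phi_s|_G$. On $G$ consider the quadratic forms
$$Q(f)=|\nabla f|^2\circ\phi_s,\qquad\tilde Q(f)=|\nabla\tilde f|^2 .$$
For $x,y\in G$ and small $\tau$, (3.1), (3.2) and (2.2) give
$$|p_\tau(\phi_sx,\phi_sy)-p_\tau(x,y)|\le C\big(g(x)+g(y)+\sqrt\tau\big)\,p_{C\tau}(x,y).$$
Multiply by $(\tilde f(x)-\tilde f(y))^2/2\tau$ and integrate over $S\times S$, where $S\subset G\cap\{g\le\lambda\}$. Lemma 2.1, applied on $S$ and on $\phi_sS$, gives
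$$\Big|\int_S\big(Q(f)-\tilde Q(f)\big)\Big|\le C\lambda\int_S\tilde Q(f).$$
As $S$ and $\lambda$ are arbitrary,
$$|Q(f)-\tilde Q(f)|\le Cg\,\tilde Q(f)\quad\text{a.e. on }G. \tag{3.5}$$
On a finite dimensional space of functions, (3.5) holds outside a single null set, so it can be polarized.

We have $\tilde f\circ\phi_\sigma=f\circ\phi_\sigma\circ\phi_s$ a.e. on $G\cap\phi_\sigma^{-1}G$. The measure of this set tends to $\mathfrak m(G)$ as $\sigma\to0$. Differentiating at $\sigma=0$ gives
$$\nabla u\cdot\nabla\tilde f=Q(u,f)\quad\text{a.e. on }G. \tag{3.6}$$
Therefore
$$|(\nabla\tilde u-\nabla u)\cdot\nabla\tilde f|=|\tilde Q(u,f)-Q(u,f)|\le Cg\,|\nabla\tilde f| .$$
Since $\phi_s|_G$ is bi-Lipschitz, we can choose $f$ with $\tilde f=\tilde u-u$ on $G$. This yields
$$|\nabla\tilde u-\nabla u|\le Cg\quad\text{a.e. on }G. \tag{3.7}$$

**Step 2: variable time.** The function $(x,s)\mapsto F(\phi_sx)$ on $G\times[-T,T]$ is $1$-Lipschitz for the distance $C\mathsf d(x,x')+|s-s'|$. Extend it with the same property, and cut it off outside $B_{40}$. Call the result $\bar F$, and set $\hat F(x,t)=\bar F(x,t-u(x))$.

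For a.e. $(x,t)\in G\times(-4,4)$, with $s=t-u(x)$, the chain rule gives
$$\partial_t\hat F=\kappa:=Q(u,F),\qquad\nabla\hat F=\nabla\tilde F-\kappa\nabla u .$$
By (3.7) and (3.5), with $\kappa$ frozen at its value at the point,
$$|\nabla\hat F|\le\tilde Q(F-\kappa u)^{1/2}+Cg\le Q(F-\kappa u)^{1/2}+Cg\le\sqrt{1-\kappa^2}+Cg .$$
By (3.6), $\nabla u\cdot\nabla\hat F=\kappa e$. This proves (3.4) on $G$ for a.e. $t$. Outside $G$ it holds because $W\ge\varepsilon$.

Finally, mollify in $t$ at scale $r$. The conditions (3.4) are convex and $W$ does not depend on $t$, so they now hold for every $t\in[-3,3]$. ∎

Put $H=\hat F(\cdot,0)$. By (2.3) there is $C_1\ge1$ with $|\partial_\rho H_\rho|\le C_1$. Since $N>4$, we can fix $\beta$ with
$$\frac1{N-2}<\beta<\frac12 .$$
Given an interval $[h_0,h_1]$ of length at most $C$, define a variable smoothing scale by
$$\rho(h)=r\Big(1+\frac{\operatorname{dist}(h,\mathbb R\setminus[h_0,h_1])}{C_1r}\Big)^{\beta}.$$
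Then $r\le\rho\le C\sqrt r$ and $|\rho'|\le1/(2C_1)$. The two bounds on $\beta$ give
$$\int_{h_0}^{h_1}\rho'^2\,dh\le Cr,\qquad\int_{h_0}^{h_1}\rho^{2-N}dh\le Cr^{3-N}. \tag{3.8}$$

**Lemma 3.7.** *Fix a constant $C_0=C_0(N)$. There is a function $\omega\ge0$ on $[h_0,h_1]$ with $\int_{h_0}^{h_1}\omega\le Cr$ such that*
$$\big(P_{\rho(h)^2}W^2\big)^{1/2}(z)\le\omega(h)\qquad\text{whenever }z\in B_{14}\text{ and }|H(z)-h|\le C_0\rho(h).$$

*Proof.* By Lemma 3.5, for $x,x'\in G\cap B_{15}$ and $|s|,|s'|\le T$,
$$|H(x)-H(x')|\le C\big(\mathsf d(\phi_sx,\phi_{s'}x')+r\big).$$
So the function $H^*(z)=\inf_{x,s}\{H(x)+C\mathsf d(z,\phi_sx)\}$ is $C$-Lipschitz and satisfies $H^*(\phi_sx)=H(x)+O(r)$. Let $\mu$ be the image of $A^2\mathfrak m|_{B_{37}}$ under $H^*$. It is a measure on $\mathbb R$ of mass at most $C\delta$.

Let $z\in B_{14}$ and $r\le R\le1$, and choose $x_0\in G\cap B_r(z)$. For a.e. $x\in B_R(z)$ and all $t\in I(x)$, (3.2) gives $\mathsf d(\phi_tx,\phi_tx_0)\le CR$. So Lemma 3.4 applies with $S=B_{37}\cap\{|H^*-H(z)|\le CR\}$, and gives
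$$(W^2)_{B_R(z)}\le CR^{1-N}\mu\big([H(z)-CR,H(z)+CR]\big)+C\delta R^{2-N}.$$
Sum over $R=2^j\rho(h)\le1$ with the Gaussian weights from (2.2). The region $\mathsf d(z,\cdot)\ge1/2$ contributes at most $Ce^{-c/r}\le C\delta$. We obtain the pointwise bound of the lemma with
$$\omega(h)^2=C\rho(h)^{2-N}\Big(\delta+\int k(h,h')\,d\mu(h')\Big),\qquad k(h,h')=\frac{\rho(h)}{\rho(h)^2+|h-h'|^2}.$$

We claim that $\int k(h,h')\,dh\le C$. If $|h-h'|\le\rho(h')$, then $k\le2/\rho(h')$. Otherwise, the bound $|\rho(h)-\rho(h')|\le r^{1-\beta}|h-h'|^\beta$ gives $k\le2\rho(h')^{1-\beta}|h-h'|^{\beta-2}$. This proves the claim.

By Cauchy–Schwarz and (3.8), $\int\omega\le C(r^{3-N}\delta)^{1/2}\le Cr$. ∎

**Theorem 3.8 (Sharp almost splitting).** *Under Assumption 3.1, let $L=\{u=0\}\cap\overline{B_7}$, with the restricted distance. Give $\mathbb R\times L$ the product distance $\mathsf d_\times=\sqrt{|t-t'|^2+\mathsf d(y,y')^2}$, and put $\eta=\delta^{1/(N-1)}$. There are a finite measure $\mathfrak m_L$ on $L$ and a Borel map $\mathrm{pr}:B_3\to L$, equal to the identity on $L\cap B_3$, such that $\Psi=(u,\mathrm{pr})$ has the following properties.*

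1. *For all $x,y\in B_3$, $\ |\mathsf d_\times(\Psi x,\Psi y)-\mathsf d(x,y)|\le C\eta$.*
2. *Every point of the unit ball of $\mathbb R\times L$ centred at $(0,o)$ is within $C\eta$ of $\Psi(B_3)$.*
3. *For every $1$-Lipschitz function $\Phi$ supported in that ball,*
$$\Big|\int_{B_3}\Phi\circ\Psi\,d\mathfrak m-\int\Phi\,dt\,d\mathfrak m_L\Big|\le C\eta .$$

*Proof.* For $z\in B_3\setminus L$ choose, in a Borel way, a point $x\in G\cap B_r(z)$. By Lemma 3.5, the trajectory of $x$ first meets $\{u=0\}$ at a time $-u(x)+O(r)$. Let $\mathrm{pr}\,z$ be the meeting point. By the same lemma,
$$\mathsf d(\mathrm{pr}\,z,\Pi_0x')\le C\big(\mathsf d(z,\phi_sx')+r\big)\qquad(z\in B_3,\ x'\in G\cap B_{15},\ |s|\le T). \tag{3.9}$$
Comparing with points of $G$ near $z$ and near $\mathrm{pr}\,z$, Lemmas 3.5 and 3.6 also give
$$H(z)=F(\mathrm{pr}\,z)+O(r),\qquad H(\mathrm{pr}\,z)=F(\mathrm{pr}\,z)+O(r),\qquad\hat F(\mathrm{pr}\,z,u(z))=F(z)+O(r). \tag{3.10}$$

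**Step 1: lower bound for $\mathsf d$.** Let $\gamma:[0,\ell]\to B_{14}$ be a unit speed geodesic from $x$ to $y$. We claim that
$$\sqrt{|H(y)-H(x)|^2+|u(y)-u(x)|^2}\le\ell+Cr. \tag{3.11}$$
We may assume $h_0:=H(x)\le h_1:=H(y)$.

The map $h\mapsto H_{\rho(h)}(\gamma(s))$ is a $\frac12$-contraction of $\mathbb R$. Its fixed point $h(s)$ is $C$-Lipschitz in $s$, and it satisfies
$$|h(s)-H(\gamma(s))|\le C_1\rho(h(s)),\qquad h(0)=h_0+O(r),\qquad h(\ell)=h_1+O(r).$$
Let $m(s)$ be $\max_{[0,s]}h$, truncated to the interval $[h_0,h_1]$. Then $m$ is non-decreasing, and $m=h$ a.e. on $\{\dot m>0\}$. Put $U(s)=u_{\rho(m(s))}(\gamma(s))$ and
$$\Lambda=e^\delta\sqrt{1+2N\rho'(m)^2\dot m^2}\ \le\ 1+C\delta+C\rho'(m)^2\dot m .$$

Fix $a\ge0$ and $b$ with $a^2+b^2=1$. We distinguish two cases.

- Where $\dot m\le a/2$, we use $|\dot U|\le\Lambda$, which follows from (2.3). It gives $a\dot m+b\dot U\le a^2/2+|b|\Lambda\le\Lambda$.
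- Where $\dot m>a/2$, we have a.e. $am+bU=(aH+bu)_{\rho(m)}(\gamma)$. By (3.4), $|\nabla(aH+bu)|\le1+CaW$. So (2.3) and Lemma 3.7 give $a\dot m+b\dot U\le\Lambda(1+Ca\,\omega(m))\le\Lambda+C\omega(m)\dot m$.

In both cases,
$$a\dot m+b\dot U\le1+C\delta+C(\omega+\rho'^2)(m)\,\dot m .$$
Integrate, using (3.8), Lemma 3.7, and the fact that $\rho(m)\le Cr$ at both ends. We get
$$a(h_1-h_0)+b\,(u(y)-u(x))\le\ell+Cr .$$
Optimizing in $(a,b)$ proves (3.11).

For $x,y\in B_3$ take $F=\mathsf d(\mathrm{pr}\,x,\cdot)$. Then (3.10) and (3.11) give $\mathsf d_\times(\Psi x,\Psi y)\le\mathsf d(x,y)+Cr$.

**Step 2: upper bound for $\mathsf d$.** Keep this $F$. Now let $\gamma:[0,\ell]\to B_{14}$ be a unit speed geodesic from $\mathrm{pr}\,x$ to $\mathrm{pr}\,y$. By (3.10), $H(\gamma(0))=O(r)$ and $H(\gamma(\ell))=\ell+O(r)$. Applying (3.11) on $[0,h]$ and on $[h,\ell]$ shows that $H(\gamma(h))=h+O(r)$. So Lemma 3.7, with $[h_0,h_1]=[0,\ell]$, applies at every point $z=\gamma(h)$.

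Let $\hat F'$ be given by Lemma 3.6 for $F'=\mathsf d(x,\cdot)$. If $\ell=0$, the upper bound follows from (3.10) and $|\partial_t\hat F'|\le1$. Otherwise put
$$q=\frac{u(y)-u(x)}{\ell},\qquad t(h)=u(x)+qh,\qquad J(h)=\big(P_{\rho(h)^2}\hat F'(\cdot,t(h))\big)(\gamma(h)).$$
By (3.10), $J(0)=O(r)$ and $J(\ell)=\mathsf d(x,y)+O(r)$.

Let $\kappa=\big(P_{\rho(h)^2}\partial_t\hat F'(\cdot,t(h))\big)(\gamma(h))$. By (3.4) and the inequalities of Minkowski and Jensen,
$$\big(P_{\rho(h)^2}|\nabla\hat F'|^2\big)^{1/2}(\gamma(h))\le\sqrt{1-\kappa^2}+C\omega(h).$$
Hence (2.3) gives
$$J'\le e^\delta\sqrt{1+2N\rho'^2}\,\big(\sqrt{1-\kappa^2}+C\omega\big)+q\kappa\le\sqrt{1+q^2}+C(\omega+\rho'^2+\delta).$$
Integration yields $\mathsf d(x,y)\le\ell\sqrt{1+q^2}+Cr$. This completes the proof of 1.

**Step 3: density.** Given $(t,y)$ in the unit ball, choose $x'\in G\cap B_r(y)$ and put $z=\Pi_tx'\in B_3$. By Lemma 3.5 and (3.9), $\Psi z$ is within $Cr$ of $(t,y)$.

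**Step 4: the measure.** Put $\vartheta(t)=(1-|t|)_+$ and $\mathfrak m_L=\mathrm{pr}_\sharp(\vartheta(u)\,\mathfrak m|_{B_3})$. Define
$$\Phi_0(t,y)=\Phi(t,y)-\vartheta(t)\int\Phi(t',y)\,dt' .$$
The difference in 3 equals $\int_{B_3}\Phi_0\circ\Psi\,d\mathfrak m$.

We have $\Phi_0=\partial_t\Xi$, where $\Phi_0$ and $\Xi$ are $C$-Lipschitz and supported in $[-1,1]\times\overline{B_1}$. By 1, their compositions with $\Psi$ vanish outside $B_{3/2}$. For $x\in G\cap B_2$ and $0\le s\le\frac12$, Lemma 3.5 and (3.9) show that $\Psi(\phi_sx)$ is within $Cr$ of $(u(x)+s,\mathrm{pr}\,x)$. Also $\mathfrak m(B_2\setminus G)\le C\delta$. Using the invariance of $\mathfrak m$ twice,
$$
\tfrac12\int\Phi_0\circ\Psi=\int_{B_2}\int_0^{1/2}\Phi_0(\Psi\phi_sx)\,ds\,d\mathfrak m=\int_{B_2}\big(\Xi(\Psi\phi_{1/2}x)-\Xi(\Psi x)\big)d\mathfrak m+O(r)=O(r).\qquad∎
$$

The classical formulation follows. In this form we do not claim that the exponent is optimal.

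**Corollary 3.9.** *Let $\mathsf Z$ be $\mathrm{RCD}(-\delta^2,N)$, with $N>4$, $\mathfrak m(B_1)=1$ and $\delta\le\delta_0(N)$. Suppose that two points $q_\pm$ satisfy $\mathsf d(o,q_\pm)\ge1/\delta$ and $\mathsf d(o,q_+)+\mathsf d(o,q_-)\le\mathsf d(q_+,q_-)+\delta$. Then the conclusions of Theorem 3.8 hold for some harmonic function $u$.*

*Proof.* Put $b_\pm=\mathsf d(\cdot,q_\pm)$. By Laplacian comparison [Gi15], the measures $C\delta\mathfrak m-\Delta b_\pm$ are non-negative on $B_{1000}$. By the weak Harnack inequality, the excess $b_++b_--\mathsf d(q_+,q_-)$ has integral at most $C\delta$ over $B_{200}$. Testing the sum of the two measures with a cut-off gives $|\Delta b_+|(B_{100})\le C\delta$.

Let $u$ be the harmonic replacement of $b_+$ in $B_{100}$, and put $k=b_+-u$. Then
$$\int\nabla k\cdot\nabla\zeta\le C\delta\|\zeta\|_\infty\qquad\text{for all }\zeta\in W_0^{1,2}(B_{100}).$$
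First take $\zeta=k$, which is bounded by the maximum principle. Then take the solution of $\Delta\zeta=\operatorname{div}(\nabla k/|\nabla k|)$, which is bounded by De Giorgi's estimate. We get $\int(|\nabla k|^2+|\nabla k|)\le C\delta$. Since $|\nabla b_+|=1$, the function $u-u(o)$ satisfies Assumption 3.1 with $C\delta$ in place of $\delta$. ∎

## 4. Stability in Obata's theorem

The first non-zero eigenvalue of an $\mathrm{RCD}(N-1,N)$ space satisfies $\lambda_1\ge N$. Equality forces the space to be a spherical suspension [Ke15b].

**Theorem 4.1.** *Let $N>3$, and let $\mathsf X$ be an $\mathrm{RCD}(N-1,N)$ space with $\mathfrak m(\mathsf X)=1$. Then*
$$\mathrm D(\mathsf X)\le C(N)\,(\lambda_1-N)^{1/N}.$$

*Proof.* Let $\lambda_1\le N+\delta$. We may assume that $\delta>0$ is small, and we put $\eta=\delta^{1/N}$. Let $\varphi$ be a first eigenfunction with $\int\varphi^2=1/(N+1)$. The cross-section will be $\mathsf Y=\{\varphi=0\}$, with the restricted distance. Let $\Sigma$ be its suspension.

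**Step 1: passing to the cone.** The cone $\mathsf Z=C(\mathsf X)$, with measure $(N+1)s^Nds\otimes\mathfrak m$, is $\mathrm{RCD}(0,N+1)$ [Ke15a]. Define $a\in[1,1+\delta]$ by $a(a+N-1)=\lambda_1$. Then $u=s^a\varphi$ is harmonic on $\mathsf Z$, and
$$|\nabla u|^2=s^{2a-2}Q,\qquad Q=a^2\varphi^2+|\nabla\varphi|^2 .$$

Bochner's inequality on $\mathsf X$ gives
$$\tfrac12\Delta Q\ge\big(\lambda_1^2/N-a^2\lambda_1\big)\varphi^2+\big(N-1-\lambda_1+a^2\big)|\nabla\varphi|^2\ge-C\delta Q .$$
Hence $Q\le e^{C\delta}P_1Q$. Since $p_1\ge c$ on $\mathsf X$, it follows that
$$\sup Q\le e^{C\delta}\Big((1-c)\sup Q+c\int Q\Big).$$
As $\int Q=1+O(\delta)$, we get $Q\le1+C\delta$ and then $\|Q-1\|_{L^1}\le C\delta$.

So Theorem 3.8 applies at the vertex, in dimension $N+1>4$, with error $C\eta$. The zero set of $u$ is $C(\mathsf Y)$, so $\Psi$ takes values in $\mathbb R\times C(\mathsf Y)=C(\Sigma)$.

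**Step 2: distances.** The point $\Psi(\frac12,x)$ has radius $\frac12+O(\eta)$. Let $\psi(x)\in\Sigma$ be its direction. By parts 1 and 2 of Theorem 3.8, the image of $\psi$ is $C\eta$-dense, and $\psi$ distorts chordal distances by at most $C\eta$. Hence
$$|\mathsf d_\Sigma(\psi x,\psi x')-\mathsf d(x,x')|\le C\eta \tag{4.1}$$
whenever one of the two distances is at most $3$. Bisecting geodesics of $\mathsf X$, we obtain $\mathsf d_\Sigma(\psi x,\psi x')\le\mathsf d(x,x')+C\eta$ for all pairs.

The opposite inequality follows in the same way, once we know that any two points $(\theta_1,y_1),(\theta_2,y_2)\in\Sigma$ have a $C\eta$-midpoint. Put $\ell=\mathsf d(y_1,y_2)$, and let $C_2$ be a large constant. If $\ell\ge\pi-C_2\eta$, a path of meridians through one of the poles is minimizing up to $C_2\eta$, and we are done.

Otherwise, let $x$ lie on a geodesic of $\mathsf X$ from $y_1$ to $y_2$. Write $\psi(x)=(\theta,y)$ and $\ell_i=\mathsf d(y,y_i)$. Note that $\psi(y_i)=(\pi/2,y_i)$. The function $t\mapsto\arcsin(\sin\theta\cos t)$ is non-increasing, $\sin\theta$-Lipschitz, and odd about $\pi/2$. Therefore
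$$\ell+C\eta\ge\sum_{i=1,2}\arccos(\sin\theta\cos\ell_i)\ge\pi-\sin\theta\,(\pi-\ell_1-\ell_2)_+ .$$
Since $\ell_1+\ell_2\ge\ell$ and $C_2$ is large, this gives $\sin\theta\ge\frac12$ and $\ell_1+\ell_2\le\ell+C\eta$.

As $x$ runs along the geodesic, $\ell_1$ thus goes from $0$ to $\ell$ with jumps of size $O(\eta)$. On $\mathbb S^2$, take the two points with colatitudes $\theta_1,\theta_2$ and longitudes $0,\ell$, and let $(\theta_*,\ell_*)$ be their midpoint. Choose $x$ with $\ell_1=\ell_*+O(\eta)$. Then $(\theta_*,y)$ is a $C\eta$-midpoint. So (4.1) holds for all pairs.

**Step 3: homogeneity.** Let $\lambda\in[\frac25,2]$. The dilation by $\lambda$ maps $\nabla u$ to a constant multiple of itself. By local uniqueness, it maps a.e. trajectory in $B_3$ to a trajectory. By (3.3), within distance $C\eta$ of any point $z=(\frac12,x)$ there is a set of positive measure of points $z'\in G$ with $\lambda z'\in G$. Using (3.9) for $z'$ and for $\lambda z'$, we find $\mathsf d(\mathrm{pr}(\lambda z),\lambda\,\mathrm{pr}\,z)\le C\eta$. Hence
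$$\mathsf d_\times\big(\Psi(s,x),(s,\psi(x))\big)\le C\eta\qquad\text{for }\tfrac15\le s\le1. \tag{4.2}$$

**Step 4: the measure.** Let $\vartheta(\theta)$ be the multiple of $\sin\theta$ with $\int\vartheta\,d\mathfrak m_N=1$. Given a $1$-Lipschitz function $\zeta$ on $\Sigma$ with $|\zeta|\le\pi$, put
$$\zeta_0(\theta,y)=\zeta(\theta,y)-\vartheta(\theta)\int\zeta(\cdot,y)\,d\mathfrak m_N,\qquad\xi(\theta,y)=\frac1{\sin^{N}\theta}\int_0^\theta\zeta_0(t,y)\sin^{N-1}t\,dt .$$
The function $\zeta_0$ is $C$-Lipschitz and has zero $\mathfrak m_N$-mean on each meridian. It follows that $|\xi|+|\partial_\theta\xi|\le C$ and $|\xi(\theta,y)-\xi(\theta,y')|\le C\sin\theta\,\mathsf d(y,y')$. So $\xi$ is $C$-Lipschitz on $\Sigma$. It satisfies
$$N\cos\theta\,\xi+\sin\theta\,\partial_\theta\xi=\zeta_0 .$$

Fix a non-zero smooth function $k\ge0$ supported in $[\frac14,\frac34]$. The derivative of $k(s)\xi$ along the factor $\mathbb R$ of $C(\Sigma)$ is
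$$\Phi=k'(s)\cos\theta\,\xi-s^{-1}k(s)\sin\theta\,\partial_\theta\xi .$$
This function is $C$-Lipschitz, and its integral on each line $\mathbb R\times\{\mathrm{pt}\}$ is zero. Moreover,
$$\int\Phi\,s^Nds=-\zeta_0\int k\,s^{N-1}ds .$$
Part 3 of Theorem 3.8 and (4.2) therefore give $|\int\zeta_0\circ\psi\,d\mathfrak m|\le C\eta$.

Let $\mathfrak m_{\mathsf Y}$ be the $\mathsf Y$-marginal of $\vartheta\,\psi_\sharp\mathfrak m$. The last estimate says that
$$\Big|\int\zeta\,d\psi_\sharp\mathfrak m-\int\zeta\,d(\mathfrak m_N\otimes\mathfrak m_{\mathsf Y})\Big|\le C\eta .$$
Taking $\zeta=1$ shows that $\mathfrak m_{\mathsf Y}$ has mass $1+O(\eta)$. After normalizing it, $W_1(\psi_\sharp\mathfrak m,\mathfrak m_N\otimes\mathfrak m_{\mathsf Y})\le C\eta$. Together with Step 2, this proves the theorem. ∎

**Remark 4.2.** An $\mathrm{RCD}(K,N)$ space is $\mathrm{RCD}(K,N')$ for every $N'\ge N$. So for $N\le4$, Theorem 3.8 holds with any exponent below $1/3$, with a constant depending also on the exponent. Applying this to the cone, the same is true of Theorems 4.1 and 5.2 for $2\le N\le3$.

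## 5. Applications

In this section $\mathsf X$ is an $\mathrm{RCD}(N-1,N)$ space with $\mathfrak m(\mathsf X)=1$. Constants may also depend on $v\in(0,1)$, locally uniformly.

### 5.1. Stability in the Lévy–Gromov and Talenti inequalities

To preserve the exponent, we need a linear bound for $\lambda_1-N$ in terms of the isoperimetric deficit.

**Proposition 5.1.** *If $\mathfrak m(E)=v$ and $\mathrm{Per}(E)\le(1+\delta)\mathcal I(v)$, with $\delta\le c$, then $\lambda_1\le N+C\delta$.*

*Proof.* Put $r_v=V^{-1}(v)$ and $\Gamma=\min\{(1-v)V,\ v(1-V)\}$. For every Lipschitz function $k$ on $[0,\pi]$,
$$\int(v-\mathbf 1_{[0,r_v]})\,k\,d\mathfrak m_N=\int_0^\pi k'\,\Gamma\,dt. \tag{5.1}$$

**Step 1: one dimension** (compare [CMM19]). Let $h$ be a $\mathrm{CD}(N-1,N)$ probability density on an interval. Let $E'$ be a set of measure $v$ and perimeter $(1+\delta')\mathcal I(v)$. We claim that
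$$\Big|\int(v-\mathbf 1_{E'})\,t\,h\,dt\Big|\ge\int_0^\pi\Gamma\,dt-C\delta'. \tag{5.2}$$
We may assume that $\delta'$ is small.

Let $t_j$ be the boundary points of $E'$, and let $s_j$ be the mass to the left of $t_j$. Since $h(t_j)\ge\mathcal I(s_j)$, we have $\sum_j\mathcal I(s_j)\le(1+\delta')\mathcal I(v)$. So the image of $E'$ under monotone transport to $\mathfrak m_N$ is almost isoperimetric. In the model space the only isoperimetric sets are the end intervals. By compactness, and after a reflection, the image is therefore close in measure to $[0,r_v]$.

Thus one of the $s_j$, say $s_0$, is close to $v$, and $\sigma=\sup_{j\ne0}\min\{s_j,1-s_j\}$ is small. The set $E'$ agrees with $\{t<t_0\}$ outside a set of measure $2\sigma$. Hence $|s_0-v|\le2\sigma$, and
$$\mathcal I(\sigma)\le(1+\delta')\mathcal I(v)-\mathcal I(s_0)\le C\delta'+C\sigma .$$
Since $\mathcal I(\sigma)/\sigma\to\infty$ as $\sigma\to0$, we get $\sigma\le C\delta'$. In particular $h(t_0)\le(1+C\delta')\mathcal I(s_0)$.

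The function $y=h^{1/(N-1)}$ satisfies $y''+y\le0$. So, after a translation, $h\le a\,h_N$ for some $a\ge1$, with equality at $t_0$. Integrating on each side of $t_0$ gives
$$s_0/a\le V(t_0)\le1-(1-s_0)/a .$$
By the concavity of $\mathcal I$ and of $\mathcal I^{N/(N-1)}$,
$$h(t_0)=a\,\mathcal I(V(t_0))\ge a\min\big\{\mathcal I(s_0/a),\ \mathcal I((1-s_0)/a)\big\}\ge a^{1/N}\mathcal I(s_0).$$
Thus $a\le1+C\delta'$ and $\|h-h_N\|_{L^1}\le C\delta'$. It follows that $E'$ differs from $[0,r_v]$ by a set of measure $O(\delta')$. Now (5.2) follows from (5.1) with $k(t)=t$.

**Step 2: a test function.** By (2.4) and (5.2), there is a $1$-Lipschitz function $\varphi$ on $\mathsf X$ with
$$\int(v-\mathbf 1_E)\varphi\,d\mathfrak m\ge\int_0^\pi\Gamma\,dt-C\delta .$$
Let $\varphi_*$ be the non-decreasing function on $([0,\pi],\mathfrak m_N)$ with the same law as $\varphi$. By the Lévy–Gromov inequality, $\varphi_*$ is $1$-Lipschitz. The Hardy–Littlewood inequality and (5.1) give $\int(1-\varphi_*')\,\Gamma\,dt\le C\delta$.

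Add a constant so that $\varphi_*(\pi/2)=\pi/2$. Then
$$\int|\varphi_*(t)-t|\,d\mathfrak m_N=\int_0^\pi(1-\varphi_*')\min\{V,1-V\}\,dt\le C\delta .$$
Consequently
$$\int\cos\varphi=O(\delta),\qquad\int\cos^2\varphi=\tfrac1{N+1}+O(\delta),\qquad\int|\nabla\cos\varphi|^2\le\tfrac N{N+1}+O(\delta).$$
Testing the Rayleigh quotient with $\cos\varphi$ minus its mean gives the result. ∎

**Theorem 5.2.** *Let $N>3$ and $v\in(0,1)$. There is $C=C(N,v)$ such that the following hold.*

1. *(Lévy–Gromov.) For every Borel set $E$ of measure $v$,*
$$\mathrm D(\mathsf X)\le C\big(\mathrm{Per}(E)-\mathcal I(v)\big)^{1/N}.$$
2. *(Talenti.) For every open set $\Omega$ of measure $v$ and every non-zero $f\in L^2(\Omega)$, with $u,w,\alpha$ as in Section 2.4,*
$$\mathrm D(\mathsf X)\le C\left(\frac{\alpha\,\|w-u^\star\|_{L^1(\mathfrak m_N)}}{\|f\|_{L^1(\Omega)}}\right)^{1/N}.$$
3. *(St. Venant.) Take $\mathcal L=\Delta$ and $f=2$, and put $T(\Omega)=\int u\,d\mathfrak m$ and $T_{N,v}=\int w\,d\mathfrak m_N$. Then*
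$$\mathrm D(\mathsf X)\le C\big(T_{N,v}-T(\Omega)\big)^{1/N}.$$

*Proof.* Since $\mathrm D(\mathsf X)\le2\pi$, only small deficits matter. Part 1 follows from Proposition 5.1 and Theorem 4.1.

For part 2, let $\delta$ be the infimum of $\mathrm{Per}(E)/\mathcal I(\mathfrak m(E))-1$ over all sets with $\mathfrak m(E)\in[v/2,v]$. By part 1, $\mathrm D(\mathsf X)^N\le C\min\{\delta,1\}$.

The upper bound for $u^\sharp$ in (2.5) remains valid when $\mathcal I$ is multiplied by $1+\delta$ on $[v/2,v]$. On that interval, $\int_0^\xi f^\sharp\ge\frac12\|f\|_{L^1}$. Hence
$$w^\sharp(s)-u^\sharp(s)\ge\frac c\alpha\min\{\delta,1\}\,\|f\|_{L^1}\qquad\text{for }0<s\le v/2 .$$
Integrating in $s$ proves part 2. Part 3 is a special case. ∎

### 5.2. Optimality of the exponents

**Proposition 5.3.** *The exponents in Theorems 3.8, 4.1 and 5.2 cannot be increased, for any $N$ in the stated ranges.*

*Proof.* Let $\mathsf X_\epsilon=[0,\pi-\epsilon]$ with the probability measure $a\,\mathfrak m_N$, where $a=1+O(\epsilon^N)$. This is an $\mathrm{RCD}(N-1,N)$ space. Every suspension has diameter $\pi$, so $\mathrm D(\mathsf X_\epsilon)\ge\epsilon/2$.

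The initial interval $\Omega$ of measure $v$ has perimeter $a\,\mathcal I(v/a)=\mathcal I(v)+O(\epsilon^N)$. By Proposition 5.1, $\lambda_1\le N+C\epsilon^N$. For $f=2$ on $\Omega$, one computes
$$u^\sharp(s)=2\int_{s/a}^{v/a}\frac{\xi}{\mathcal I(\xi)^2}\,d\xi .$$
So $0\le w-u^\star\le C\epsilon^N$. This settles Theorems 4.1 and 5.2.

For Theorem 3.8, consider the cone over $\mathsf X_\epsilon$. By Step 1 of the proof of Theorem 4.1, it satisfies Assumption 3.1 in dimension $N+1$ with $\delta=C\epsilon^N$. Suppose that parts 1 and 2 of Theorem 3.8 hold with error $\eta'$. The first paragraph of Step 2 of that proof, applied near the two poles, gives $\pi\le\operatorname{diam}\mathsf X_\epsilon+C\eta'$. Hence $\eta'\ge c\epsilon\ge c\,\delta^{1/N}$. ∎

## 6. Appendix: the case of a smooth Riemannian manifold

A complete $n$-manifold with $\mathrm{Ric}\ge-\delta$ is an $\mathrm{RCD}(-\delta,n)$ space. So Theorem 3.8 holds for such manifolds when $n\ge5$, with error $C(n)\delta^{1/(n-1)}$ and with no lower bound on the volume. In positive curvature we have the following.

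**Theorem 6.1.** *Let $M$ be a closed manifold of dimension $n\ge4$ with $\mathrm{Ric}\ge n-1$, endowed with its normalized volume. Then*
$$\mathrm D(M)\le C(n)\,(\lambda_1-n)^{1/n},$$
*and the exponent in this inequality is optimal among smooth manifolds. The estimates of Theorem 5.2 hold with $N=n$.*

*Proof.* Only the optimality remains to be shown. Fix a smooth function $k:[0,\infty)\to[0,1]$, equal to $1$ near $0$ and vanishing on $[1,\infty)$. Solve
$$f''+\big(1+\epsilon^{-2}k(t/\epsilon)\big)f=0,\qquad f(0)=0,\quad f'(0)=1 .$$
Rescaling by $\epsilon$ shows that $f(t)=a\sin(t+t_0)$ for $t\ge\epsilon$, with $a\asymp1$ and $t_0\asymp\epsilon$. Reflect $f$ at $t=\pi/2-t_0$.

Then $f''\le-f$ and $f'^2+f^2\le1$. So $dt^2+f^2g_{\mathbb S^{n-1}}$ is a smooth metric on the sphere with sectional curvature at least $1$. Its diameter is $\pi-2t_0$, hence $\mathrm D(M)\ge c\epsilon$. The test function $\cos(t+t_0)$ has zero mean and gives $\lambda_1\le n+C\epsilon^n$. ∎
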